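# The Bethe algebra of a flag variety is a logarithmic quantum K-ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rimányi, Tarasov and Varchenko used K-theoretic stable envelopes to make the XXZ Bethe algebra act on the equivariant K-theory of the cotangent bundle of a type A flag variety. They proved that a limit of this algebra is the algebra of ordinary multiplication operators. They conjectured that the algebra itself gives Givental–Lee quantum multiplication. We extend their theorem to all orders in the quantum parameters, and prove its analogue for every $G/P$. The quantum product that occurs is defined by stable maps, twisted by the exterior algebra of logarithmic one-forms. We also show that the conjecture is false without a twist, already for $T^*\mathbb P^2$.

## 1. Introduction

### 1.1. Previous results

The paper [RTV] has two main results. The first (Theorem 3.1) constructs K-theoretic stable envelopes for $T^*X$, where $X$ is a partial flag variety of $GL_n$. They define an action of a Bethe algebra $\mathcal B^q$ on equivariant K-theory. The second (Theorems 11.12 and 12.3) identifies the limit of $\mathcal B^q$ as $q_{k+1}/q_k\to0$ with the algebra of multiplication operators. Conjecture 13.15 of [RTV] asserts that $\mathcal B^q$ gives the stable-map quantum product of Givental and Lee [G, Lee].

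The stable envelopes have since been constructed for all $G/P$ and identified with motivic Chern classes [O, SZZ, FRW, AMSS]. This paper improves the second theorem. The best earlier results that I know in this direction are the following.

* In *quasimap* quantum K-theory, the Bethe algebra was obtained by Pushkar–Smirnov–Zeitlin for Grassmannians and by Koroteev–Pushkar–Smirnov–Zeitlin for type A flags [PSZ, KPSZ]; see also [AO]. This theory uses the presentation of $T^*X$ as a quiver variety.
* For *stable maps*, Huq-Kuruvilla matched a modified theory of $T^*\mathbb P^n$ with the quasimap ring [H2]. She also proved the presentation predicted in [RTV] for the compact limit $h\to0$ [H3].
* Liu [Liu] found that a twist which works for projective spaces loses self-duality for flag varieties, and suggested that a further twist is needed. Yan [Y] related type A vertex functions to values of big twisted $J$-functions, including that of the Hirzebruch theory of [H1]. The untwisted stable-map ring was expected to differ from the quasimap ring [H3, §1].
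* In *cohomology*, the quantum ring of $T^*(G/P)$ and its shift operators are known in all types [BMO, Su, CCCL].

We give a stable-map K-theoretic product for every $G/P$, determine it completely, and show that in type A it is exactly the product of [RTV].

### 1.2. The logarithmic quantum product

Let $G$ be a connected complex reductive group, with $T\subset B\subset P$ and Weyl group $W$. Put $X=G/P$, $m=\dim X$ and $r=|W/W_P|$. Let $\Phi_P$ be the set of roots of the unipotent radical of $P$, and let $\varrho$ be their sum. Set
$$R=K_T(\mathrm{pt})[h],\qquad \mathbf k=\operatorname{Frac}(R\otimes\mathbb C),\qquad \mathsf K=K_T(X)[h],\qquad V=\mathsf K\otimes_R\mathbf k .$$
Thus $\mathsf K[h^{-1}]=K_{T\times\mathbb C^*}(T^*X)$. Write $\lambda_{-h}(E)=\sum_p(-h)^p\bigwedge^pE$ and $\Lambda=\lambda_{-h}(\Omega^1_X)$. The class $\Lambda$ is invertible in $V$ and in $K_T(X)[[h]]$.

Let $Z\to M$ be an equivariant map of smooth quasi-projective $T$-varieties. Extend it to a proper equivariant map $\bar f:\bar Z\to M$, where $\bar Z$ is smooth and $D=\bar Z\setminus Z$ is a simple normal crossing divisor. Put
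$$L(Z/M)=\bar f_*\,\lambda_{-h}\big(\Omega^1_{\bar Z}(\log D)\big).$$
This class is independent of $\bar Z$ (see §2). For the Schubert cell $X_u=BuP/P$, of dimension $\ell(u)$, set $\kappa_u=L(X_u/X)$. By triangularity of their fixed point restrictions, the $\kappa_u$ form a basis of $V$. In type A they are the stable envelope classes of [RTV] (see §5).

Let $\Gamma=\operatorname{Hom}(X^*(P),\mathbb Z)$, and let $\mu\mapsto\bar\mu$ be the surjection $X_*(T)\to\Gamma$. A $P$-reduction of a $G$-bundle on $\mathbb P^1$ has a *degree* $d\in\Gamma$, where $d(\chi)$ is the degree of the line bundle associated with $-\chi$. This applies in particular to maps $\mathbb P^1\to X$.

Degrees of such maps are nonnegative combinations of the images of the simple coroots outside the Levi subgroup. The notation $[[Q]]$ means power series in the corresponding monomials $Q^d$. Choose an embedding $\Gamma\to\mathbb R$ that is positive on these coroots, and let $\mathbb F$ be the resulting Novikov field over $\mathbf k$. It contains $\mathbf k[\Gamma]$ and $\mathbf k[[Q]]$. Put $V_{\mathbb F}=V\otimes_{\mathbf k}\mathbb F$.

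Fix distinct points $p_1,p_2,p_3\in\mathbb P^1$. The space $M_d$ of degree $d$ maps $\mathbb P^1\to X$ is smooth of dimension $m+d(\varrho)$, if nonempty. It is the interior of Kontsevich's space $\overline M_{0,3}(X,d)$ [FP]. Let $(\overline M_d,D_d)$ be a $G$-equivariant log resolution of that space and its boundary, unchanged over $M_d$. Define
$$\langle a_1,a_2,a_3\rangle=\sum_dQ^d\,\chi\Big(\overline M_d,\ \lambda_{-h}\big(\Omega^1(\log D_d)\big)\prod_{j=1}^3\mathrm{ev}_j^*\frac{a_j}{\Lambda}\Big).\tag{1.1}$$
Write $\langle\cdots\rangle_d$ for the coefficient of $Q^d$. It depends only on $L(M_d/X^3)$. Hence it is independent of the resolution, and it is symmetric because $PGL_2$ permutes the $p_j$.

We have $\langle a,b,c\rangle_0=\chi(X,abc/\Lambda^2)$, so the form $\langle\cdot,\cdot,1\rangle$ is nondegenerate on $V_{\mathbb F}$. Following Givental and Lee, define a product by
$$\langle a*b,c,1\rangle=\langle a,b,c\rangle\quad\text{for all }c.\tag{1.2}$$

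### 1.3. The R-matrix operators

Let $\widetilde W=X_*(T)\rtimes W$. Write $t^\mu$ for translations and $\bar x\in W$ for the finite part of $x\in\widetilde W$. This group is generated by its length-zero elements and its simple reflections $s_i$. The latter are:

* $s_\alpha$ for each simple root $\alpha$, in which case we put $\alpha_i=\alpha$;
* $t^{-\theta^\vee}s_\theta$ for the highest root $\theta$ of each simple factor, in which case we put $\alpha_i=-\theta$.

The group acts on *labels* $\xi=(u,d)\in W/W_P\times\Gamma$ by
$$w(u,d)=(wu,d),\qquad t^\mu(u,d)=\big(u,\ d-\overline{u^{-1}\mu}\big).$$
Call $\xi$ *$i$-low* if $u^{-1}\alpha_i\in\Phi_P$. If $u^{-1}\alpha_i$ is a root of the Levi subgroup, then $s_i\xi=\xi$. Otherwise exactly one of $\xi,s_i\xi$ is $i$-low.

The vectors
$$e_{(u,d)}=h^{-\ell(u)-d(\varrho)}Q^{-d}\kappa_u$$
form a $\mathbf k$-basis of $V[\Gamma]$. We abbreviate $e_u=e_{(u,0)}$. Let each generator of $\widetilde W$ act on $V[\Gamma]$ as follows, semilinearly with respect to the action of its finite part on $\mathbf k$. A length-zero element $\pi$ sends $e_\xi$ to $e_{\pi\xi}$. If $s_i\xi=\xi$, then $s_ie_\xi=e_\xi$. If $\xi$ is $i$-low, $\xi'=s_i\xi$ and $\zeta=e^{-\alpha_i}$, then
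$$s_ie_\xi=\frac{(1-h)\zeta\,e_\xi+h(1-\zeta)\,e_{\xi'}}{1-h\zeta},\qquad
s_ie_{\xi'}=\frac{(1-\zeta)\,e_\xi+(1-h)\,e_{\xi'}}{1-h\zeta}.\tag{1.3}$$

These operators commute with every $Q^d$. We show in §3 that they define an action of $\widetilde W$. Let $H_\mu$ be the operator of $t^\mu$. It is $\mathbf k[\Gamma]$-linear and is an explicit product of trigonometric R-matrices. Operators of this kind are familiar from Cherednik's affine qKZ equations [C].

### 1.4. Results

**Theorem A.** *Let $X=G/P$ be any flag variety.*

1. *The product $*$ is commutative and associative, has unit $1$, and preserves $\mathsf K[[Q]]$. At $Q=0$ it is the ordinary product. At $h=0$ it is the Givental–Lee product of $QK_T(X)$.*
2. *The algebra of $*$-multiplication operators on $V_{\mathbb F}$ is the algebra generated by the $H_\mu$.*
3. *Choose $\mu$ so that the integers $(u\varrho)(\mu)$, $u\in W/W_P$, are distinct. Then $H_\mu$ has simple spectrum, $1$ is a cyclic vector for it, and*
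$$\big(\varphi(H_\mu)1\big)*b=\varphi(H_\mu)b$$
*for every polynomial $\varphi$. In particular, the ring $V_{\mathbb F}$ is semisimple, and its structure constants are rational functions of $Q$.*

Such $\mu$ exist because the stabilizer of $\varrho$ is $W_P$.

Now let $G=GL_n$, and let $X$ parametrize flags with $\dim F_k/F_{k-1}=n_k>0$ for $1\le k\le N$. We identify the ring of [RTV] with $\mathsf K[h^{-1}]\otimes\mathbb C$ by taking $z_i=e^{-\varepsilon_i}$ and taking the $\gamma_{k,j}$ to be the Chern roots of $(F_k/F_{k-1})^*$. Let $\delta_k\in\Gamma$ be the image of any $\varepsilon_i$ in the $k$th block. Set
$$q_k=h^{n_1+\dots+n_{k-1}}Q^{-\delta_k}.\tag{1.4}$$
The Novikov variables are then $Q^{\delta_k-\delta_{k+1}}=h^{-n_k}q_{k+1}/q_k$.

Put $R'=\mathbb C(h)[z_1^{\pm1},\dots,z_n^{\pm1}]$ and $\mathsf K'=\mathsf K\otimes_RR'$. Let $\mathcal B$ be the $R'[[Q]]$-algebra of operators on $\mathsf K'[[Q]]$ generated by the coefficients of the normalized Bethe series $B^q_{p,\pm}/(q_1\cdots q_p)$ of [RTV, §10.4].

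**Theorem B.** *The Bethe algebra $\mathcal B$ is exactly the algebra of $*$-multiplication operators on $\mathsf K'[[Q]]$. The multiplication $*^q$ of [RTV, §13.4], with indeterminate parameters (1.4), equals $*$.*

At $Q=0$ this is the second main theorem of [RTV].

**Theorem C.** *For $X=\mathbb P^{n-1}$ with $n\ge3$, the Bethe algebra is not the algebra of untwisted Givental–Lee multiplication operators of $T^*X$. Thus [RTV, Conjecture 13.15] is false as stated. The algebras remain different after inverting $h$, inverting all $z_i$ and $\gamma_{k,j}$, rescaling $Q$ by an element of $\mathbf k^\times$, or conjugating by multiplication by an invertible class.*

The main step is to show that $H_\mu$ can be moved from one argument of (1.1) to another. We count reductions of a $G$-bundle that can be obtained by modifying the trivial bundle at either of two marked points. The use of such bundles goes back to Seidel [Se] and to the shift operators of [BMO, MO, CCCL]. The local computation is a motivic version of the classical Hecke equivariance of Eisenstein series, with Lusztig's periodic module [Lu] behind the labels.

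## 2. Logarithmic classes

We use the equivariant motivic Chern transformation [BSY; FRW, §2; AMSS], with $y=-h$. To a $T$-variety $Z$ over a smooth quasi-projective $T$-variety $M$, it assigns a class $mC(Z/M)\in K_T(M)[h]$. This class is additive in $Z$, commutes with proper pushforward, and satisfies $mC(M/M)=\lambda_{-h}(\Omega^1_M)$. For a smooth equivariant map $g:M'\to M$,
$$mC(Z\times_MM'/M')=\lambda_{-h}(\Omega^1_g)\,g^*mC(Z/M).$$

For smooth $Z$, inclusion–exclusion over the boundary strata gives
$$mC(Z/M)=\bar f_*\big(\lambda_{-h}(\Omega^1_{\bar Z}(\log D))\otimes\mathcal O(-D)\big).$$
The Serre dual of $\Omega^p(\log D)(-D)$ is $\Omega^{\dim Z-p}(\log D)$. So Grothendieck duality, combined with $h\mapsto h^{-1}$, sends $mC(Z/M)$ to $h^{-\dim Z}L(Z/M)$. This proves that $L(Z/M)$ is well defined.

Let $\vee$ be the involution of $\mathbf k$ inverting $h$ and all characters of $T$. For any $Z$ and any fixed point $o\in M^T$, put
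$$\sigma_o(Z/M)=\left(\frac{mC(Z/M)|_o}{\lambda_{-h}(T_o^*M)}\right)^{\!\vee}.$$
For smooth $Z$ of pure dimension, the duality above gives
$$\sigma_o(Z/M)=h^{\dim M-\dim Z}\,\frac{L(Z/M)|_o}{\lambda_{-h}(T_o^*M)}.\tag{2.1}$$

We need three properties.

**(S1)** The quantity $\sigma_o$ is additive in $Z$. It is unchanged under a bijective equivariant morphism over $M$, since in characteristic zero such a morphism is an isomorphism on suitable invariant strata.

**(S2)** If $M'\to M$ is smooth and equivariant, and sends a fixed point $o'$ to $o$, then $\sigma_{o'}(Z\times_MM'/M')=\sigma_o(Z/M)$.

**(S3)** Let $M'\to M$ be an equivariant $\mathbb P^1$-bundle. Suppose its fiber over $o$ has fixed points $o_0,o_1$ with tangent characters $\zeta,\zeta^{-1}\neq1$. Then, for $Z$ over $M'$,
$$\sigma_o(Z/M)=\frac{h-\zeta}{h(1-\zeta)}\,\sigma_{o_0}(Z/M')+\frac{1-h\zeta}{h(1-\zeta)}\,\sigma_{o_1}(Z/M').$$

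Property (S2) is the smooth pullback formula. For (S3), push forward and apply localization on the fiber. Before applying $\vee$, a fixed point with tangent character $\zeta$ has coefficient $(1-h\zeta^{-1})/(1-\zeta^{-1})$.

**Lemma 2.1.** *Let $S=(G/B)^3$ and $o=(w_1B,w_2B,w_3B)$ with $w_j\in W$. Let*
$$Z=\{(f,g_1B,g_2B,g_3B)\in M_d\times S:\ f(p_j)\in g_jX_{u_j}\text{ for all }j\}.$$
*Then, with the natural left action of $W$ on $V$,*
$$\sigma_o(Z/S)=h^{2m-d(\varrho)-\sum_j\ell(u_j)}\,\langle w_1\kappa_{u_1},w_2\kappa_{u_2},w_3\kappa_{u_3}\rangle_d .$$

*Proof.* Let $O_u=\{(y,gB):y\in gX_u\}\subset X\times G/B$. Choose a smooth $G$-equivariant normal crossing compactification $\bar O_u$ mapping to $X\times G/B$. By homogeneity, both projections of $\bar O_u$ are locally trivial fibrations compatible with the boundary. The second projection gives
$$L(O_u/(X\times G/B))|_{X\times\{wB\}}=\lambda_{-h}(T^*_{wB}(G/B))\cdot w\kappa_u.\tag{2.2}$$

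The first projection shows that
$$\bar Z=\overline M_d\times_{X^3}\prod_j\bar O_{u_j}$$
is a smooth normal crossing compactification of $Z$. In its K-theory, omitting pullbacks,
$$\Omega^1_{\bar Z}(\log)=\Omega^1_{\overline M_d}(\log)+\sum_j\big(\Omega^1_{\bar O_{u_j}}(\log)-\mathrm{ev}_j^*\Omega^1_X\big).$$
Base change applies because $\prod_j\bar O_{u_j}$ is flat over $X^3$. The pushforward of $\lambda_{-h}(\Omega^1_{\bar Z}(\log))$ to $\overline M_d\times S$ is therefore
$$\lambda_{-h}(\Omega^1(\log D_d))\prod_j(\mathrm{ev}_j\times\mathrm{pr}_j)^*\frac{L(O_{u_j}/(X\times G/B))}{\Lambda}.$$
Push forward to $S$, restrict to $o$ and use (2.2). This gives
$$L(Z/S)|_o=\lambda_{-h}(T_o^*S)\,\langle w_1\kappa_{u_1},w_2\kappa_{u_2},w_3\kappa_{u_3}\rangle_d.$$
Finally, $\dim S-\dim Z=2m-d(\varrho)-\sum_j\ell(u_j)$. Apply (2.1). ∎

## 3. Hecke modifications

### 3.1. The local computation

A *parabolic bundle* will mean a $G$-bundle on $\mathbb P^1$ with a $B$-reduction of its fiber at each $p_j$. A $P$-reduction $f$ of such a bundle has a degree $d$ and relative positions $u_j\in W/W_P$ at the $p_j$. We call $(u_1,d)$ its *label at $p_1$*.

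Let $t$ be a local coordinate at $p_1$. Put $\mathcal O=\mathbb C[[t]]$ and $\mathcal K=\mathbb C((t))$, and let $\mathcal I\subset G(\mathcal O)$ be the preimage of $B$. We represent elements of $\widetilde W$ in $G(\mathcal K)$. Those of length zero normalize $\mathcal I$.

Let $\mathcal P_i=\mathcal I\cup\mathcal Is_i\mathcal I$. Let $U_i\subset\mathcal I$ and $U_{-i}$ be the corresponding affine root subgroups; their $T$-weights are $\alpha_i$ and $-\alpha_i$. Then
$$\mathbb P^1\cong\mathcal P_i/\mathcal I=\{1\}\sqcup U_is_i=U_{-i}\sqcup\{s_i\}.\tag{3.1}$$

Choose a trivialization $\tau$ on the formal disc at $p_1$, compatible with the $B$-reduction. The *modification by* $g\in G(\mathcal K)$ is the parabolic bundle that is unchanged away from $p_1$ and has $\tau g$ as such a trivialization. Since $X$ is proper, every $P$-reduction of the old bundle extends uniquely to the new one. Its positions at $p_2,p_3$ do not change.

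**Lemma 3.1.** *Let a reduction have label $\eta$ at $p_1$.*

*(a) After modification by a length-zero element $\pi$, its label is $\pi^{-1}\eta$.*

*(b) After modification by a point of $\mathcal P_i/\mathcal I$, its label is $\eta$ or $s_i\eta$. If these differ, exactly one point gives the $i$-low label.*

*Proof.* Define $\operatorname{val}:P(\mathcal K)\to\Gamma$ by $\operatorname{val}(p)(\chi)=\operatorname{ord}_t\chi(p)$, and let $P^\circ$ be its kernel. We have
$$G(\mathcal K)=G(\mathcal O)P(\mathcal K),\qquad G(\mathcal O)\cap P(\mathcal K)=P(\mathcal O),\qquad G(\mathcal O)=\bigsqcup_u\mathcal IuP(\mathcal O).$$
Hence labels correspond bijectively to double cosets, by $(u,d)\mapsto\mathcal I\,u\,t^{-\tilde d}P^\circ$, where $\tilde d$ is any cocharacter lifting $d$. Left multiplication on the representatives $ut^{-\tilde d}$ induces the action of §1.3.

Write the reduction on the disc as $\tau kP$ with $k\in G(\mathcal O)$. Its label is the double coset of $kt^{-\tilde d}$. Write $g^{-1}k=k'p$ with $k'\in G(\mathcal O)$ and $p\in P(\mathcal K)$. The modified reduction has local frame $\tau gk'=\tau kp^{-1}$, so its degree is $d-\operatorname{val}(p)$. Its label is therefore the double coset of $g^{-1}kt^{-\tilde d}$. This proves (a).

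For (b), write $\eta=(u,d)$. Change $\tau$ by an element of $\mathcal I$ so that $kt^{-\tilde d}\in\nu P^\circ$, where $\nu=ut^{-\tilde d}$. If $u^{-1}\alpha_i$ is a root of $P$, then $\nu^{-1}U_i\nu\subset P^\circ$. So the point $1$ gives $\eta$, and every point of $U_is_i$ gives $s_i\eta$. Otherwise $-u^{-1}\alpha_i\in\Phi_P$ and $\nu^{-1}U_{-i}\nu\subset P^\circ$. Then every point of $U_{-i}$ gives $\eta$, and the point $s_i$ gives the low label $s_i\eta$. By (3.1), this covers all cases. ∎

### 3.2. Invariants of equivariant parabolic bundles

Let $\mathfrak M$ be the moduli stack of parabolic bundles. It is a smooth algebraic stack with affine diagonal of finite type; see [W] for the underlying stack of $G$-bundles. By Beauville–Laszlo gluing [BL], modifications can be made in families. Modification by a length-zero element is an automorphism of $\mathfrak M$. Modifications by $\mathcal P_i/\mathcal I$ form the Hecke correspondence
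$$\mathfrak M\longleftarrow\mathfrak H_i\longrightarrow\mathfrak M,$$
both of whose projections are $\mathbb P^1$-bundles.

Let $\mathcal E$ be a parabolic bundle on which $T$ acts by automorphisms. A *chart* for $\mathcal E$ consists of a smooth quasi-projective $T$-variety $S$, a fixed point $o$, and a $T$-equivariant family of parabolic bundles over $S$. We require that $S\to\mathfrak M$ be smooth and that the fiber at $o$ be equivariantly isomorphic to $\mathcal E$.

Let $Z(S)\to S$ parametrize the $P$-reductions of degree $d$ with positions $u_1,u_2,u_3$. It is a quasi-projective $T$-variety, being locally closed in a relative Hilbert scheme with fixed Hilbert polynomial. Set
$$F(\mathcal E;u_1,u_2,u_3;d)=\sigma_o(Z(S)/S).$$

This is independent of the chart. Indeed, given two charts $S,S'$, the isomorphism scheme $S\times_{\mathfrak M}S'$ is affine of finite type over $S\times S'$ and smooth over both factors. It carries a $T$-action, and an equivariant isomorphism of the two marked fibers is a fixed point. The two spaces of reductions have the same pullback to it. Now apply (S2).

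For $x\in\widetilde W$, let $\mathcal E_x^{(j)}$ be the modification by $x$ at $p_j$ of the trivial bundle with its standard $B$-reductions. Left multiplication by $T$ extends to it, because $x$ normalizes $T$. Fix $u_2,u_3$, and abbreviate
$$F_x(\xi)=F(\mathcal E^{(1)}_x;u,u_2,u_3;d),\qquad \xi=(u,d).$$

**Proposition 3.2.** *Every $\mathcal E_x^{(1)}$ has a chart. For $\pi$ of length zero, $F_{x\pi}(\xi)=F_x(\pi\xi)$. If $s_i\xi=\xi$, then $F_{xs_i}(\xi)=F_x(\xi)$. If $\xi$ is $i$-low, $\xi'=s_i\xi$ and $\zeta=e^{-\bar x\alpha_i}$, then*
$$F_{xs_i}(\xi)=\frac{(1-h)\zeta F_x(\xi)+h(1-\zeta)F_x(\xi')}{1-h\zeta},\qquad
F_{xs_i}(\xi')=\frac{(1-\zeta)F_x(\xi)+(1-h)F_x(\xi')}{1-h\zeta}.$$

*Proof.* The trivial $G$-bundle is open in the stack of $G$-bundles, since $H^1(\mathbb P^1,\mathcal O_{\mathbb P^1})=0$. Thus $(G/B)^3$ is a chart for $\mathcal E^{(1)}_w$ for every $w\in W$.

Suppose that $(S,o)$ is a chart for $\mathcal E_x^{(1)}$. Form the $\mathbb P^1$-bundle $S'=S\times_{\mathfrak M}\mathfrak H_i$ over $S$, and equip it with the modified family. Its classifying map $S'\to\mathfrak H_i\to\mathfrak M$ is smooth. The fiber of $S'$ over $o$ is $x\mathcal P_i/\mathcal I$. It has fixed points $o_0=x$ and $o_1=xs_i$, with tangent characters $\zeta$ and $\zeta^{-1}$.

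So $(S',o_0)$ is a chart for $\mathcal E_x^{(1)}$, and $(S',o_1)$ is a chart for $\mathcal E_{xs_i}^{(1)}$. Modifying the family on $S$ by $\pi$ gives a chart for $\mathcal E_{x\pi}^{(1)}$. By induction, all the required charts exist.

Write $Z_\eta(S)$ and $Z_{\eta'}(S')$ for the spaces of reductions with the indicated labels at $p_1$. Let
$$C_{\eta,\eta'}\subset Z_\eta(S)\times_SZ_{\eta'}(S')$$
be the closed invariant subvariety on which the two reductions agree away from $p_1$. Let $\eta,\eta'$ range over one orbit $\mathfrak o$ of $s_i$. By Lemma 3.1(b), both maps
$$\bigsqcup_{\eta'}Z_{\eta'}(S')\longleftarrow\bigsqcup_{\eta,\eta'}C_{\eta,\eta'}\longrightarrow\bigsqcup_\eta Z_\eta(S)\times_SS'$$
are bijective. Applying (S1) and (S2) at $o_1$ gives
$$\sum_{\eta\in\mathfrak o}F_{xs_i}(\eta)=\sum_{\eta\in\mathfrak o}F_x(\eta).\tag{3.2}$$
This settles the case $s_i\xi=\xi$. The same comparison, using Lemma 3.1(a), proves the formula for $\pi$.

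Now let $\mathfrak o=\{\xi,\xi'\}$ with $\xi$ low. By Lemma 3.1(b), each map $C_{\eta,\xi}\to Z_\eta(S)$ is bijective. So is $C_{\xi,\xi}\sqcup C_{\xi',\xi}\to Z_\xi(S')$. Properties (S1) and (S3) give
$$F_x(\xi)+F_x(\xi')=\sigma_o(Z_\xi(S')/S)=\frac{h-\zeta}{h(1-\zeta)}F_x(\xi)+\frac{1-h\zeta}{h(1-\zeta)}F_{xs_i}(\xi).$$
Solving gives the first formula. The second then follows from (3.2). ∎

### 3.3. Moving a translation between marked points

**Proposition 3.3.** *The formulas of §1.3 define an action of $\widetilde W$ that extends the natural action of $W$. For all $\mu\in X_*(T)$ and $a,b,c\in V_{\mathbb F}$,*
$$\langle H_\mu a,b,c\rangle=\langle a,H_\mu b,c\rangle.\tag{3.3}$$

*Proof.* Choose a word for $x$ in the generators, and let $x$ act through that word. Writing $[Q^0]$ for the constant term, we claim that
$$F_x(\xi)=h^{2m}\,[Q^0]\,\langle x e_\xi,e_{u_2},e_{u_3}\rangle.\tag{3.4}$$
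For the empty word this is Lemma 2.1. When a generator is appended on the right, both sides obey the same recursion, by Proposition 3.2, (1.3) and semilinearity. This proves (3.4).

Varying $d$ in $\xi=(u,d)$ recovers every coefficient of $\langle xe_u,e_{u_2},e_{u_3}\rangle$. By nondegeneracy, $xe_u$ is independent of the word. Hence we have a group action. For $x\in W$, comparison with Lemma 2.1 shows that it is the natural action.

Let $\phi$ be a rational function on $\mathbb P^1$ with divisor $p_2-p_1$. Left multiplication by $\mu(\phi)$ is an isomorphism
$$\mathcal E^{(1)}_{t^\mu}\cong\mathcal E^{(2)}_{t^\mu}.$$
It takes values in $T$, so it is equivariant and preserves the three $B$-reductions. The two bundles therefore have the same invariants $F$. Apply (3.4) and its counterpart at $p_2$:
$$[Q^0]\langle H_\mu e_{(u_1,d)},e_{u_2},e_{u_3}\rangle=[Q^0]\langle e_{u_1},H_\mu e_{(u_2,d)},e_{u_3}\rangle.$$
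This holds for all $d,u_1,u_2,u_3$, which proves (3.3). ∎

## 4. Proof of Theorem A

**Step 1: simple spectrum.** In the basis $(e_u)$, the entries of $H_\mu$ are regular at $h=1$. At that value, (1.3) becomes $s_ie_\xi=e_{s_i\xi}$. Hence $H_\mu$ specializes to the diagonal matrix with entries $Q^{\overline{u^{-1}\mu}}$. For $\mu$ as in part 3, these entries are distinct, as one sees by evaluating their exponents on $\varrho$. The characteristic polynomial of $H_\mu$ therefore has nonzero discriminant.

**Step 2: the multiplication operators.** Put
$$\mathcal A=\{A\in\operatorname{End}V_{\mathbb F}:\ \langle Aa,b,c\rangle=\langle a,Ab,c\rangle\text{ for all }a,b,c\}.$$
By symmetry, an element of $\mathcal A$ can be moved between any two arguments. For $A,A'\in\mathcal A$,
$$\langle AA'a,b,c\rangle=\langle a,Ab,A'c\rangle=\langle A'Aa,b,c\rangle.$$
Thus $AA'=A'A$, and it follows that $\mathcal A$ is a commutative algebra. It contains every $H_\mu$ by (3.3).

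For $\epsilon\in\{1,\Lambda\}$, the form $\langle\cdot,\cdot,\epsilon\rangle$ is nondegenerate, because its degree zero term is. Since $\langle Aa,b,\epsilon\rangle=\langle a,b,A\epsilon\rangle$, the map
$$\mathcal A\to V_{\mathbb F},\qquad A\mapsto A\epsilon\tag{4.1}$$
is injective. Step 1 gives $\dim\mathcal A\ge r$. Consequently (4.1) is bijective, and $\mathcal A=\mathbb F[H_\mu]$ for $\mu$ as in part 3.

If $A\in\mathcal A$ and $A1=a$, then $\langle Ab,c,1\rangle=\langle a,b,c\rangle$, so $Ab=a*b$. Thus $A\mapsto A1$ is an isomorphism from $\mathcal A$ onto $(V_{\mathbb F},*)$. This proves associativity, commutativity, the unit property, and parts 2 and 3. Rationality follows because the matrix of $H_\mu$ has entries in $\mathbf k[\Gamma]$.

**Step 3: no localization is needed.** By $G$-equivariance, $\mathrm{ev}_2:\overline M_d\to X$ is a locally trivial fibration compatible with the boundary. Hence $\mathrm{ev}_2^*\Omega_X^1$ is a subbundle of $\Omega^1(\log D_d)$. The denominator at the second point in (1.1) therefore cancels, and
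$$\langle\Lambda a,b,\Lambda c\rangle\in R[[Q]]\qquad\text{for }a,b,c\in\mathsf K[[Q]].$$
Modulo $Q$, this expression is $\chi(X,abc)$.

The Euler pairing on the free $R$-module $\mathsf K$ is perfect. So for $a\in\mathsf K[[Q]]$ there is a unique endomorphism $A_a$ of $\mathsf K[[Q]]$ with
$$\langle\Lambda,A_ab,\Lambda c\rangle=\langle\Lambda a,b,\Lambda c\rangle .$$
Modulo $Q$, it is multiplication by $a$. The element of $\mathcal A$ sending $\Lambda$ to $\Lambda a$ satisfies the same equation, so it equals $A_a$. Thus $A_a$ is $*$-multiplication by $A_a1$.

The $R[[Q]]$-linear map $a\mapsto A_a1$ is the identity modulo $Q$, hence is an automorphism of $\mathsf K[[Q]]$. Therefore $*$ preserves $\mathsf K[[Q]]$, and it reduces to the ordinary product at $Q=0$.

**Step 4: the specialization $h=0$.** By Step 3, for $a,b,c\in\mathsf K$ we may regard (1.2) as an identity in $K_T(\mathrm{pt})[[h]][[Q]]$. At $h=0$, the classes $\Lambda$ and $\lambda_{-h}(\Omega^1(\log D_d))$ both become $1$. Kontsevich's space has finite quotient singularities [FP], and these are rational. So (1.1) becomes the Givental–Lee three-point function of $X$, and (1.2) becomes the definition of their product. ∎

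## 5. Proof of Theorem B

Index the fixed points by ordered set partitions $I=(I_1,\dots,I_N)$ of $\{1,\dots,n\}$ with $|I_k|=n_k$. We use the following facts from [RTV].

**(a)** The stable envelope maps send the standard tensor basis vector $v_I$ to
$$\mathrm{Stab}_w(v_I)=\kappa_{w,I}=w\kappa_{\mathrm{id},w^{-1}I}.$$
The quantum loop algebra acts on K-theory by transport through $\mathrm{Stab}_{\mathrm{id}}$. This action commutes with permutations of the $z_i$ (Theorem 8.5, the remark after it, Lemma 11.5 and §12.1).

**(b)** The Bethe algebra is commutative (Theorem 10.3). On the weight space under consideration, its first generating series is the expansion of
$$\operatorname{tr}_0\Big(\Delta^{(0)}\mathcal R^{(0,n)}(z_n/v)\cdots\mathcal R^{(0,1)}(z_1/v)\Big)\prod_i\frac{1-hz_i/v}{1-z_i/v}.\tag{5.1}$$
Here $\Delta=\operatorname{diag}(q_kh^{-n_1-\dots-n_{k-1}})$, and $\mathcal R$ is the trigonometric R-matrix, whose value at $1$ is the flip (§§7.2, 10.4, 11.1).

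**(c)** For the cycle $c=s_1\cdots s_{n-1}$, iteration of Theorem 7.1 gives
$$\mathrm{Stab}_c^{-1}\mathrm{Stab}_{\mathrm{id}}=\mathcal R^{(1,n)}(z_n/z_1)\cdots\mathcal R^{(1,2)}(z_2/z_1).$$

**The stable bases agree.** For the minimal partition, $\kappa_I$ and $\kappa_{\mathrm{id},I}$ both restrict to $\prod_{\beta\in\Phi_P}(1-e^\beta)$ at the base point and to zero elsewhere [RTV, Lemmas 6.2 and 6.4]. If $\ell(s_iI)>\ell(I)$, then (1.3) reads
$$s_i\kappa_I=\frac{(1-h)\zeta\,\kappa_I+(1-\zeta)\,\kappa_{s_iI}}{1-h\zeta},\qquad\zeta=z_i/z_{i+1}.$$
The classes $\kappa_{\mathrm{id},I}$ obey the same recursion [RTV, Theorem 6.10]. It determines $\kappa_{s_iI}$ from $\kappa_I$, so $\kappa_I=\kappa_{\mathrm{id},I}$ for all $I$.

**A residue of the transfer matrix.** By (b), (c) and (1.4), the residue of (5.1) at $v=z_1$ acts on K-theory as a nonzero scalar multiple of $\mathrm{Stab}_{\mathrm{id}}\,\Delta^{(1)}\,\mathrm{Stab}_c^{-1}$. This operator is
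$$c\kappa_I\longmapsto Q^{-\delta_k}\kappa_{cI}\qquad\text{when }n\in I_k.\tag{5.2}$$
It belongs to $\mathbb F\mathcal B$, since a residue of a matrix-valued rational function lies in the span of its expansion coefficients.

The element $\pi=t^{-\varepsilon_1}c$ has length zero. Hence, for $n\in I_k$,
$$H_{-\varepsilon_1}(c\,e_I)=\pi e_I=e_{(cI,\delta_k)}.$$
Counting inversions gives
$$\ell(I)-\ell(cI)=\sum_{j>k}n_j-\sum_{j<k}n_j=\delta_k(\varrho).$$
The powers of $h$ therefore cancel, and $H_{-\varepsilon_1}$ is precisely the operator (5.2).

**Equality of the algebras.** By (a), $\mathbb F\mathcal B$ is stable under conjugation by $W$. It therefore contains every $H_{-\varepsilon_i}$. Being finite-dimensional, it contains their inverses, so it contains $\mathcal A$. Since $\mathcal A$ is generated by an operator with simple spectrum, it is maximal commutative. Thus $\mathbb F\mathcal B=\mathcal A$.

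Each $A\in\mathcal B$ is consequently $*$-multiplication by $A1\in\mathsf K'[[Q]]$. Modulo $Q$, the normalized Bethe generators become generators of the Gelfand–Zetlin algebra. By [RTV, Theorem 12.3], the submodule $\mathcal B\cdot1$ surjects onto $\mathsf K'$. Nakayama's lemma gives $\mathcal B\cdot1=\mathsf K'[[Q]]$. This proves the first assertion.

The product $*^q$ has unit $1$, and its multiplication operators lie in the Bethe algebra with $z$-coefficients [RTV, Lemma 13.14]. By (4.1), exactly one product has these two properties, namely $*$. ∎

The construction of $*^q$ in [RTV] relies on their Theorem 13.3, whose proof is deferred there. The argument above proves the existence and uniqueness of a product with these two properties without using that theorem.

## 6. Proof of Theorem C

Let $X=\mathbb P^{n-1}$, let $Q$ be its Novikov variable, and put $x=[\mathcal O(-1)]$. The fixed point values of $x$ are $x_i=z_i^{-1}$. Let $1_i\in V$ be the fixed point idempotents, so that
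$$\chi(X,1_i)=\prod_{k\ne i}(1-x_i/x_k)^{-1}.$$

### 6.1. The Bethe product

We claim that
$$x*b=xb-\frac{(1-h)Q}{1-h^nQ}\,\chi(X,xb)\,\lambda_{-h}(\Omega_X^1).\tag{6.1}$$

Identify $V$ with the polynomials in $x$ of degree less than $n$. By [RTV, §4.2],
$$\kappa_i=\prod_{j<i}(1-hz_jx)\prod_{j>i}(1-z_jx).$$
Put $p(x)=\prod_j(1-z_jx)$. The same polynomials represent the elements of
$$\mathbb F[x]/\big(p(x)-Qp(hx)\big).$$
In this ring, multiplication by $(1-hz_1x)/(1-z_1x)$ sends $c\kappa_i$ to $\kappa_{i+1}$ for $i<n$, and sends $c\kappa_n$ to $Q^{-1}\kappa_1$. By (5.2), it is a scalar multiple of $H_{-\varepsilon_1}$. This element generates the ring, so all multiplication operators of the ring lie in $\mathcal A$. Its product is therefore $*$.

Let $b_{\rm top}$ be the coefficient of $x^{n-1}$ in $b$, and let $p_{\rm top}$ be the leading coefficient of $p$. Reducing $xb$ modulo the relation and evaluating at $x_i$ gives
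$$(x*b)(x_i)=x_ib(x_i)+\frac{Q\,p(hx_i)}{1-h^nQ}\cdot\frac{b_{\rm top}}{p_{\rm top}}.$$
We have $p(hx_i)=(1-h)\Lambda|_i$. Also $b_{\rm top}/p_{\rm top}=-\chi(X,xb)$, as one checks on the $1_j$. This proves (6.1).

### 6.2. The Givental–Lee product

Let $\circ$ be the untwisted equivariant product of $T^*X$, and let $\hbar^{-1}$ be the character scaling the fibers. The degree zero three-point invariant is
$$\chi\big(X,\ abc/\lambda_{-\hbar}(T_X)\big).$$

On a line, $\Omega_X^1$ restricts to $\mathcal O(-2)\oplus\mathcal O(-1)^{n-2}$, which has no sections. Thus degree one stable maps to $T^*X$ are stable maps to $X$. The obstruction bundle has rank one, with fiber $H^1(C,f^*\Omega^1_X)\otimes\hbar^{-1}$ at $f:C\to X$. The differential of $f$ identifies the first factor with $H^1(C,\omega_C)=\mathbb C$. Hence
$$\mathcal O^{\rm vir}=(1-\hbar)\,\mathcal O_{\overline M_{0,3}(X,1)}.$$

Along the universal curve $\overline M_{0,3}(X,1)\to\overline M_{0,2}(X,1)$, the class $1$ pushes forward to $1$, and the pullback of $x$ pushes forward to $0$. The evaluation map $\overline M_{0,2}(X,1)\to X\times X$ is a birational morphism of smooth projective varieties. So the degree one invariant of $(x,b,c)$ vanishes, and that of $(a,b,1)$ equals $(1-\hbar)\chi(X,a)\chi(X,b)$. The definition of the product now gives
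$$x\circ b=xb-(1-\hbar)Q\,\chi(X,xb)\,\lambda_{-\hbar}(T_X)+O(Q^2).\tag{6.2}$$

### 6.3. Comparing the eigenlines

In the basis $(1_i)$, each of the operators (6.1) and (6.2) has the form
$$\operatorname{diag}(x_i)+QE+O(Q^2),$$
where $E$ has rank one. Each has simple spectrum, so its eigenlines are those of the whole corresponding algebra. They are spanned by
$$1_j+Q\sum_{i\ne j}C_{ij}1_i+O(Q^2),\qquad C_{ij}=\frac{E_{ij}}{x_j-x_i}.$$
Since $n\ge3$ and $E_{ij}E_{ji}=E_{ii}E_{jj}$, we can form
$$J=\frac{C_{12}C_{21}}{C_{13}C_{31}}=\frac{E_{22}\,(x_1-x_3)^2}{E_{33}\,(x_1-x_2)^2}.$$
This depends only on the algebra. It is unchanged by rescaling $Q$, and by conjugating by multiplication by an invertible class, which is a diagonal matrix.

Up to factors independent of $i$, the diagonal entries in the two cases are
$$E^{\rm Bethe}_{ii}=x_i\prod_{k\ne i}\frac{1-hx_i/x_k}{1-x_i/x_k},\qquad
E^{\rm GL}_{ii}=x_i\prod_{k\ne i}\frac{1-\hbar x_k/x_i}{1-x_i/x_k}.$$
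Keep all variables except $x_2$ fixed and generic. Then $J^{\rm Bethe}$ tends to zero both as $x_2\to0$ and as $x_2\to\infty$. This property is preserved when $h$, or all the $x_i$, are inverted.

On the other hand, as $x_2\to0$, the entry $E^{\rm GL}_{22}$ has exact order $x_2^{2-n}$, and $E^{\rm GL}_{33}$ has exact order $x_2$. So $J^{\rm GL}$ has a pole of order $n-1$. The two algebras therefore differ under every identification listed in Theorem C. ∎
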